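\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\sect}[1]{\par\bigskip\bigskip\noindent{\bf\large #1}\par\nopagebreak\medskip}

\begin{document}

\title{Negatively Curved Manifolds that Do Not Virtually Fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A closed manifold {\it virtually fibers} if one of its finite covers is a fiber bundle over the circle. Closed negatively curved $3$-manifolds virtually fiber, and the same is conjectured for real hyperbolic manifolds of every odd dimension. We prove that this fails in variable negative curvature: for every $n\geq 9$ there is a closed Riemannian $n$-manifold, with sectional curvatures in $[-4,-1]$, that does not virtually fiber. The manifolds are built with Ontaneda's normal smooth atlases. The obstruction is a square integrable harmonic form on an intermediate cover. We also give, for every $n\geq5$, a closed aspherical $n$-manifold with word hyperbolic fundamental group that does not virtually fiber.
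\end{abstract}

\sect{Section 0. Introduction.}

By geometrization and Agol's theorem \cite{Ag}, every closed negatively curved $3$-manifold has a finite cover that fibers over the circle. The Euler characteristic rules this out for even dimensional hyperbolic manifolds, but it says nothing in odd dimensions. Question: does every closed odd dimensional Riemannian manifold of negative sectional curvature virtually fiber? We show that the answer is no, even if the curvature is quarter pinched.

For real hyperbolic manifolds a positive answer is conjectured; see Kielak's survey \cite{Ki}. Fibered examples of finite volume are known in dimensions $5$ and $7$ \cite{IMM, Gu}. In the other direction, Avramidi, Okun and Schreve found closed locally CAT(0) manifolds that do not virtually fiber in all odd dimensions $\geq7$ \cite{AOS1}, and then a closed aspherical $7$-manifold with word hyperbolic fundamental group that does not virtually fiber \cite{AOS2}. The latter is the closest earlier result. It rests on mod $p$ homology growth, and the construction does not provide a negatively curved metric, not even a singular one. As they point out, the locally symmetric examples with vanishing virtual first Betti number have higher rank or even dimension.

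Our method has two steps. First we take a quaternionic hyperbolic manifold $A$ and place it, with a very wide normal tube, inside a closed negatively curved manifold $M$. The key idea in this step comes from Ontaneda's paper \cite{O1}: a smoothly triangulated manifold has an atlas of {\it normal charts}, which respect both the product structure along each simplex and the rays normal to it. Since squared distances add in such charts, radial objects can be built one link at a time, by induction on the codimension. In the second step we take any finite cover of $M$ and collapse each lift of $A$ to a point. The result is still negatively curved, and by property (T) no map to the circle is lost. In its universal cover, geodesic projection to the link of a collapsed point pulls the volume form of a lift of $A$ back to a square integrable form. This is incompatible with fibering.

Covers are always connected. A group has {\it type $F_r$} if it has a classifying space with finite $r$-skeleton. If a closed aspherical manifold fibers over the circle, then its fundamental group maps onto $\Z$ with a kernel that has type $F_r$ for all $r$.

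\head{Main Theorem.} {\it For every $n\geq9$ there is a closed connected Riemannian $n$-manifold $M$, with sectional curvatures in $[-4,-1]$, such that no finite cover of $M$ fibers over the circle.}

\head{Addendum to Main Theorem.} {\it Write $n=4m+r$ with $1\leq r\leq4$. We can choose $M$ so that no epimorphism from a finite index subgroup of $\pi_1M$ onto $\Z$ has kernel of type $F_r$.}

\head{Remarks.}

\noindent{\bf 1.} We do not obtain Riemannian examples in dimensions $5$ and $7$. By Proposition 1.1 they would follow from a closed negatively curved $4$-manifold all of whose finite covers have $b_1=0$. Theorem 2.1 gives examples in all dimensions $\geq5$ in the class considered in \cite{AOS2}, that of closed aspherical manifolds with word hyperbolic fundamental group.

\noindent{\bf 2.} Manifolds like ours have appeared before. Nguyen Phan \cite{NP} used Riemannian hyperbolization \cite{O2} to realize a given manifold as a totally geodesic hypersurface. Lafont and Ruffoni \cite{LR} used this construction and lattices in $Sp(2,1)$ to get negatively curved manifolds of dimension $\geq9$ with residually finite fundamental group. What is new here is the obstruction to fibering.

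\noindent{\bf 3.} Lemma 1.2 is a form of Ontaneda's hyperbolization with point singularities \cite{O2}, and we claim no novelty for it. We give a short proof, from \cite{O1}, of exactly the statement we need. It uses his hyperbolic extensions, the warping trick of Farrell and Jones \cite{FJ}, and a variant of the pieces of Charney and Davis \cite{CD}. Projection to the link of a cone point is used in \cite{DJW}, and comparing contraction with volume growth is a familiar method in $L^p$-cohomology \cite{Pa}.

\noindent{\bf 4.} Our harmonic forms do not live on the universal cover, so they do not contradict the Singer conjecture. The fibering conjecture for real hyperbolic manifolds is also untouched, but a proof of it must use more than quarter pinching.

\head{Example.} The case $r=1$ can be seen directly. Let $A$ be a closed totally geodesic hypersurface in a closed negatively curved $n$-manifold, and assume that $\pi_1A$ has property (T). Suppose that a finite cover $M'$ fibers with connected fiber $F$, and let $A'\subset M'$ be a component of the preimage of $A$. Since $b_1(A')=0$ we have $\pi_1A'\subset\pi_1F$. The index is finite, because $A'$ and $F$ are closed aspherical manifolds of the same dimension. But the limit set of $\pi_1A'$ is an $(n-2)$-sphere, while that of the normal subgroup $\pi_1F$ is the whole sphere at infinity. This is a contradiction. In higher codimension, which we need when $n\equiv3$ mod $4$, the index is infinite and this argument gives nothing.

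\medskip
Section 1 contains the proof of the Main Theorem, and Section 2 treats word hyperbolic fundamental groups. Two auxiliary lemmas are proved in an appendix.

\sect{Section 1. Proof of Main Theorem.}

We prove the following more general statement.

\head{Proposition 1.1.} {\it Let $a<n\leq2a$ and $r=n-a$. Let $0<\nu<1<\kappa$, with $(n-1)\kappa<2a$. Let $A$ be a closed connected oriented Riemannian $a$-manifold with curvatures in $[-\kappa^2,-\nu^2]$ and injectivity radius at least $\pi$. Then there are a closed connected Riemannian $n$-manifold $M$ and a nonempty disjoint union $\cA\subset M$ of totally geodesic copies of $A$ such that:}
\begin{enumerate}
\item[{\bf (1)}] {\it The curvatures of $M$ lie in $[-\kappa^2,-\nu^2]$.}
\item[{\bf (2)}] {\it If $M'$ is a finite cover of $M$, and an epimorphism $\phi:\pi_1M'\to\Z$ vanishes on every component of the preimage of $\cA$, then $\ker\phi$ is not of type $F_r$.}
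\end{enumerate}

\head{Proof of Main Theorem and its Addendum assuming Proposition 1.1.}
Put $a=4m$. Then $m\geq2$ and $a<n\leq2a$. Choose $\kappa\in(1,2)$ with $(n-1)\kappa<2a$, and let $\nu=\kappa/2$. Let $A$ be a closed quaternionic hyperbolic manifold of real dimension $a$ \cite{Bo}, scaled so that its curvatures lie in $[-\kappa^2,-\nu^2]$. Its fundamental group is residually finite, so after passing to a finite cover $A$ is oriented and has injectivity radius at least $\pi$. By Kostant's theorem $\pi_1A$ has property (T) (see \cite{BHV}), so every finite cover of $A$ has $b_1=0$. Hence the hypothesis on $\phi$ in (2) always holds. Multiplying the metric of $M$ by $\nu^2$ finishes the proof.

\medskip
The {\it hyperbolic cone of radius $T$} over a closed Riemannian manifold $(N,h)$ is $[0,T)\times N/\{0\}\times N$, with the metric $dt^2+\sinh^2t\,h$. We allow $N$ to be disconnected. The manifold $M$ will come from the next lemma.

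\head{Lemma 1.2.} {\it Let $(N,h)$ be a closed Riemannian $(n-1)$-manifold, $n\geq2$, and let $\epsilon>0$. For every sufficiently large $T$ there are a compact connected space $Y$ and a nonempty finite set $V\subset Y$ such that $Y-V$ is a Riemannian $n$-manifold and:}
\begin{enumerate}
\item[(a)] {\it The points of $V$ are the vertices of disjoint open hyperbolic cones of radius $2T$ over $(N,h)$.}
\item[(b)] {\it Outside the concentric cones of radius $T$, the curvatures are within $\epsilon$ of $-1$.}
\end{enumerate}

We begin its proof by recalling the result of \cite{O1}. Let $L$ be the barycentric subdivision of a smooth triangulation of $N$. Each vertex $v$ has a color $c(v)\in\{1,\dots,n\}$, and the vertices of a simplex have distinct colors. We regard a simplex $\sigma$ as a set of vertices and allow $\sigma=\emptyset$. Let $L_\sigma$ be the link of $\sigma$, so that $L_\emptyset=L$, and put $k(\sigma)=n-|\sigma|$.

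Let $C_\sigma$ be the set of vectors $z=(z_v)$, indexed by the vertices of $L_\sigma$, with $z_v\geq0$ and with support a simplex of $L_\sigma$. Write $C=C_\emptyset$, and let $\rho=|z|$ be the Euclidean norm. The set $\{\rho=1\}$ is $L_\sigma$ with its all-right spherical structure. The Main Theorem of \cite{O1} and its Addendum give the following.

\head{Theorem (Ontaneda).} {\it There are $\theta\in(0,\pi/4)$, homeomorphisms $\ell_\sigma:\bS^{k(\sigma)-1}\to L_\sigma$ for $\sigma\neq\emptyset$, and a smooth structure on $L$ diffeomorphic to that of $N$, for which all the normal charts}
$$\D^{k(\sigma)}\times\dot\sigma\to L,\qquad (su,p)\mapsto\cos(\theta s)\,p+\sin(\theta s)\,\ell_\sigma(u)$$
{\it are smooth open embeddings. Here $\dot\sigma$ is the open spherical simplex, $|u|=1$ and $0\leq s<1$.}

\medskip
Identify $L$ with $N$ by a diffeomorphism, and give $C-\{0\}=(0,\infty)\times L$ the product smooth structure. For $\sigma\neq\emptyset$ identify $C_\sigma$ with $\R^{k(\sigma)}$ by the cone of $\ell_\sigma$. This identification preserves norms and commutes with dilations. For $\sigma\subsetneq\tau$ there is an open inclusion
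$$\iota_{\sigma\tau}:(0,\infty)^{\tau-\sigma}\times C_\tau\longrightarrow C_\sigma-\{0\},$$
and at the image of $(y,z)$ we have
\begin{equation}\rho^2=|y|^2+|z|^2.\end{equation}

\head{Lemma 1.3.} {\it Every $\iota_{\sigma\tau}$ is a smooth open embedding.}

\head{Proof.} These maps are injective, so we only have to show that they are local diffeomorphisms. Write $\iota_\tau=\iota_{\emptyset\tau}$. On the set $\{|z|<|y|\tan\theta\}$ the map $\iota_\tau$ is, up to a smooth change of variables, the cone of a normal chart. So it is a local diffeomorphism there. For $\emptyset\neq\sigma\subsetneq\tau$ we have
$$\iota_\tau=\iota_\sigma\circ(1\times\iota_{\sigma\tau}).$$
Given $w$ in the domain of $\iota_{\sigma\tau}$, take $y\in(0,\infty)^\sigma$ with $|y|\tan\theta>|w|$. Then $\iota_\tau$ is a local diffeomorphism at $(y,w)$, and so is $\iota_\sigma$ at $(y,\iota_{\sigma\tau}w)$. Hence so is $\iota_{\sigma\tau}$ at $w$.

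It remains to treat $\iota_\sigma$ at a point whose support $\tau$ is larger than $\sigma$. Such a point is the image under $1\times\iota_{\sigma\tau}$ of some $(y,0)\in(0,\infty)^\tau\times C_\tau$. Since $\iota_\tau$ is a local diffeomorphism at $(y,0)$, the same identity applies. This proves the lemma.

\medskip
A Riemannian metric $e$ on an open subset of $C_\sigma-\{0\}$ is {\it radial} if
$$e=d\rho^2+\rho^2h_s,\qquad s=\log\rho,$$
where the $h_s$ are metrics on open subsets of $L_\sigma$. It is {\it $\delta$-slow} if moreover $-\delta h_s\leq\partial_s^ih_s\leq\delta h_s$ for $i=1,2$. Let $E$ be the vector field generating the dilations and let $D=\mathcal{L}_E-2$, where $\mathcal L$ is the Lie derivative. Then the two conditions read
$$e(E,\cdot)=\tfrac12d(\rho^2),\qquad-\delta e\leq D^ie\leq\delta e\quad(i=1,2).$$
In this form they also make sense at the origin when $\sigma\ne\emptyset$. From (1) and $D|dy|^2=0$ we get the fact that drives the induction: {\it if $e$ is radial and $\delta$-slow on $C_\tau$, then so is $|dy|^2+e$ on $(0,\infty)^{\tau-\sigma}\times C_\tau\subset C_\sigma$.}

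\head{Lemma 1.4.} {\it For every $\delta>0$ there are $b>0$ and $\delta$-slow radial metrics $e_\sigma$ on the $C_\sigma$ (on $C-\{0\}$ if $\sigma=\emptyset$) such that:}
\begin{enumerate}
\item[(i)] {\it Near the origin, $e_\emptyset=d\rho^2+\rho^2h$, and $e_\sigma$ is the Euclidean metric of $\R^{k(\sigma)}$ for $\sigma\neq\emptyset$.}
\item[(ii)] {\it If $\sigma\subsetneq\tau$, then $e_\sigma=|dy|^2+e_\tau$ on $(b,\infty)^{\tau-\sigma}\times C_\tau$.}
\end{enumerate}

\head{Proof.} Let {\bf S}($k$) be the statement of the lemma, for all $\delta$, restricted to the simplices with $k(\sigma)\leq k$. For $k=0$ the cones are points. Assume {\bf S}($k-1$), apply it with $\delta/2$, and let $k(\sigma)=k$.

For each vertex $v$ of $L_\sigma$, put the metric $dz_v^2+e_{\sigma\cup v}$ on the open set $\{z_v>b\}=(b,\infty)\times C_{\sigma\cup v}$. It is smooth by Lemma 1.3. If the sets for $v$ and $w$ meet, then $\sigma\cup v\cup w$ is a simplex, and by (ii) both metrics equal $dz_v^2+dz_w^2+e_{\sigma\cup v\cup w}$ on the intersection. These sets cover $\{\rho>b\sqrt n\}$. So we get a $\delta/2$-slow radial metric $d\rho^2+\rho^2h_s$, defined for all $s>s_0=\log(b\sqrt n)$.

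Choose a smooth function $\psi$ with $\psi(s)=s_0+1$ for $s\leq s_0$, $\psi(s)=s$ for $s\geq s_0+2$, $0\leq\psi'\leq1$ and $|\psi''|\leq1$. The family $h_{\psi(s)}$ is $\delta$-slow, and it is constant for $s\leq s_0$. On a long interval to the left of $s_0$, interpolate by convex combinations between this constant metric and the round metric of $\bS^{k-1}$ (or $h$, if $\sigma=\emptyset$). If the interval is long enough, the family is still $\delta$-slow. This defines $e_\sigma$, and (i) holds. Nothing was changed for $s\geq s_0+2$, so (ii) holds once $b$ is replaced by $\exp(s_0+2)$. This proves {\bf S}($k$), and the lemma.

\medskip
For $\lambda>0$ and a radial metric $e$, write $e^\lambda=d\rho^2+\rho^2h_{\log(\rho/\lambda)}$. This is $\lambda^2$ times the pull-back of $e$ by $z\mapsto z/\lambda$. Hence the $e_\sigma^\lambda$ satisfy (ii) with $\lambda b$ in place of $b$.

We identify $\HH^n$ with $\R^n$, with the metric $|dx|^2-dx_0^2$, where $x_0=\sqrt{1+|x|^2}$. Similarly, for $e$ radial on $C_\sigma$ and $j=|\sigma|$, define on $\R^j\times C_\sigma$
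$$g(e)=|dy|^2+e-dx_0^2,\qquad x_0=\sqrt{1+|y|^2+\rho^2}.$$
This is invariant under the Lorentz transformations of $(x_0,y)$ that preserve the sign of $x_0$. If we put $\rho=\sinh t$, then $(x_0,y)/\cosh t$ lies on the unit hyperboloid, and
\begin{equation}g(e)=dt^2+\cosh^2t\;g_{\HH^j}+\sinh^2t\;h_{\log\sinh t}.\end{equation}
Where $e$ is Euclidean, $g(e)$ is the metric of $\HH^n$. The next two lemmas are proved in the Appendix.

\head{Lemma 1.5.} {\it There is a constant $c_n$ with the following property. Let $e$ be a $\delta$-slow radial metric on $C_\sigma-\{0\}$, with $0<\delta\leq1$, and let $0<\rho_0<\rho_1$. Then, for all large $\lambda$, the curvatures of $g(e^\lambda)$ on $\{\lambda\rho_0\leq\rho\leq\lambda\rho_1\}$ are within $c_n\delta$ of $-1$.}

\head{Lemma 1.6.} {\it For every $R>0$ there are a compact connected hyperbolic $n$-manifold with corners $Q$ and a continuous map $x:Q\to[0,\infty)^n$ such that:}
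\begin{enumerate}
\item[(a)] {\it Let $p\in Q$ and $I\subset\{1,\dots,n\}$. Suppose $x_i(p)<R$ for $i\in I$, and $x_i(p)>0$ for $i\notin I$. Then $x_I=(x_i)_{i\in I}$ can be completed to an isometry $(x_I,y)$ from a neighborhood of $p$ onto an open subset of $[0,\infty)^I\times\R^{n-|I|}\subset\HH^n$.}
\item[(b)] {\it The set $x^{-1}([0,R)^n)$ is a nonempty finite disjoint union of open sets, each mapped by $x$ homeomorphically onto $[0,R)^n$.}
\end{enumerate}

\head{Proof of Lemma 1.2.} Let $T$ be so large that $dt^2+\sinh^2t\,h$ has curvatures within $\epsilon$ of $-1$ for $t\geq T$. Apply Lemma 1.4 with $\delta=\min(1,\epsilon/c_n)$. Choose $\rho_0<b$ so that (i) holds on $\{\rho\leq\rho_0\}$, and put $\rho_1=b\sqrt n$. Choose $\lambda$ so large that Lemma 1.5 applies to every $e_\sigma$ and $\lambda\rho_0>\sinh2T$. Finally take $Q$ from Lemma 1.6, with $R>\lambda b$.

Define the folding map $\varphi:C\to[0,\infty)^n$ by $\varphi_i(z)=\sum_{c(v)=i}z_v$; each sum has at most one nonzero term. Let
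$$Y=\{(p,z)\in Q\times C:\ x(p)=\varphi(z)\},\qquad V=\{(p,z)\in Y:\ z=0\}.$$
By Lemma 1.6(b) the set $V$ is finite and nonempty. The space $Y$ is a union of copies of $Q$, one for each top simplex of $L$, and each copy contains $V$. So $Y$ is compact and connected.

Call $\sigma$ {\it admissible} at $(p,z)\in Y-V$ if $z_v>\lambda b$ for all $v\in\sigma$, and $x_i(p)<R$ for all $i$ in the set $I$ of colors missing from $\sigma$. This is an open condition. The simplex $\{v:z_v>\lambda b\}$ is admissible and contains every other admissible simplex.

Let $\sigma$ be admissible at a point. Take $y$ as in Lemma 1.6(a), and let $z'\in C_\sigma$ be obtained from $z$ by deleting the coordinates in $\sigma$. Then $(p,z)\mapsto(y(p),z')$ maps a neighborhood of the point homeomorphically onto an open subset of $\R^{|\sigma|}\times C_\sigma$. Indeed, $z'$ determines $x_I(p)$, then $(x_I,y)$ determines $p$, and $z_v=x_{c(v)}(p)$ for $v\in\sigma$. We take these maps as charts, with the metrics $g(e_\sigma^\lambda)$.

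Two choices of $y$ differ by a Lorentz transformation of $(x_0,y)$, which gives a smooth isometric change of charts. If $\sigma\subsetneq\tau$ are both admissible, we can take as $y$ for $\tau$ the $y$ for $\sigma$ together with the functions $x_{c(v)}=z_v$, $v\in\tau-\sigma$. The change of charts is then $1\times\iota_{\sigma\tau}$. It is a smooth open embedding by Lemma 1.3, and an isometry by (ii) and (1). Thus $Y-V$ is a Riemannian manifold.

By Lemma 1.6(b), the points of $V$ have disjoint neighborhoods $\{z\in C:|z|<R\}$, with metric $g(e_\emptyset^\lambda)$. So (a) follows from (i), (2) and $\sinh2T<\lambda\rho_0<R$. To check (b), use at each point the largest admissible $\sigma$, so that $|z'|\leq\lambda\rho_1$. If $|z'|\geq\lambda\rho_0$, Lemma 1.5 applies. Otherwise the metric is hyperbolic when $\sigma\neq\emptyset$, and is $dt^2+\sinh^2t\,h$ when $\sigma=\emptyset$. This proves Lemma 1.2.

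\head{Proof of Proposition 1.1.}
We first construct $M$. Choose $\epsilon>0$ small, and then $T$ large, so that $\epsilon\leq\min(\kappa^2-1,1-\nu^2)$ and
\begin{equation}\frac{2a\mu}{1+\pi/(2T)}>(n-1)\kappa,\qquad\mbox{where }\mu=\sqrt{1-\epsilon}.\end{equation}
Apply Lemma 1.2 to $N=A\times\bS^{r-1}$, with the product metric $h=g_A+g_{\bS}$. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$, and put
$$f(t)=\sinh t+\chi(t-T)\,e^{-t}.$$
Then $f=\cosh t$ for $t\leq T-2$, $f=\sinh t$ for $t\geq T-1$, and $0\leq f-\sinh t\leq1$. We obtain $M$ from $Y$ by replacing each cone of radius $2T$ by the {\it tube} $A\times\D^r_{2T}$, with the metric
\begin{equation}dt^2+\sinh^2t\;g_{\bS}+f(t)^2g_A.\end{equation}
Here $\D^r_{2T}$ is the open disc of radius $2T$ and $t$ is its radial coordinate. The cores $A\times\{0\}$ are totally geodesic, and $\cA$ is their union.

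For $t\leq T-2$ the metric (4) is the warped product $\HH^r\times_{\cosh t}A$. Consider a plane with an orthonormal basis whose components tangent to $A$ are $u,w$. By the Bishop--O'Neill formula \cite{BO}, its curvature is
$$-1+\frac{|u\wedge w|^2}{\cosh^2t}\,\big(K_A(u,w)+1\big).$$
Since $|u\wedge w|\leq1$, this lies in $[-\kappa^2,-\nu^2]$. For $T-2\leq t\leq T$ the curvatures of (4) tend uniformly to $-1$ as $T\to\infty$, because $f\to\infty$ while $f'/f$ and $f''/f$ tend to $1$. Elsewhere Lemma 1.2(b) applies. So statement (1) of the proposition holds if $T$ is large.

\medskip
We now prove statement (2). Type $F_r$ passes to subgroups of finite index, so we may assume that $M'$ is oriented. The components $A_i$ of the preimage of $\cA$ are finite covers of $A$, with disjoint tubes $A_i\times\D^r_{2T}$. Let $Y'$ be obtained from $M'$ by collapsing each $A_i$ to its own point, called a {\it vertex}, and changing $f$ back to $\sinh t$. Then each tube becomes the hyperbolic cone of radius $2T$ over $A_i\times\bS^{r-1}$. We give $Y'$ the length metric.

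The manifold $A_i\times\bS^{r-1}$ has curvature at most $1$ and injectivity radius at least $\pi$. Hence it is CAT(1), and its hyperbolic cone is CAT($-1$) \cite[II.4.16, II.3.14]{BH}. With Lemma 1.2(b), this shows that $Y'$ is locally CAT($-\mu^2$). So its universal cover $Z$ is CAT($-\mu^2$) \cite[II.4.1]{BH}.

Let $G=\pi_1Y'$, and let $\hM\to M'$ be the pull-back of the $G$-cover $Z\to Y'$. The natural map $q:\hM\to Z$ is $1$-Lipschitz. The preimage of a vertex is a copy of some $A_i$, and $q$ is a diffeomorphism over the complement of the vertices. In particular $\hM$ is connected, so $\pi_1M'\to G$ is onto.

A map $M'\to\bS^1$ that induces $\phi$ is null-homotopic on each $A_i$. After a homotopy it is constant on each $A_i$, and it descends to $Y'$. Hence {\it $\phi$ factors through $G$.}

\head{Lemma 1.7.} {\it There is a nonzero square integrable harmonic $r$-form on $\hM$.}

\head{Proof.} Fix a vertex $v\in Z$ and let $A_0=q^{-1}(v)$, a closed oriented $a$-manifold. For $p\in\hM$ write
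$$d(p)=d_Z(v,q(p)),\qquad\hat d(p)=d_{\hM}(A_0,p),$$
and let $\gamma_p$ be the geodesic of $Z$ from $v$ to $q(p)$. For $p\notin A_0$, the initial direction of $\gamma_p$ is a point of $A_0\times\bS^{r-1}$. Let $P(p)$ be its first coordinate. In the tube about $A_0$ this is the product projection, so we get a retraction $P:\hM\to A_0$.

Angles at $v$ are at most the comparison angles in the plane of curvature $-\mu^2$. Since $q$ is $1$-Lipschitz, it follows that $P$ is locally Lipschitz and $|dP|\leq\mu/\sinh(\mu d)$ almost everywhere. Also $|dP|\leq1$ near $A_0$. Therefore the $a$-form
$$\omega=P^*\mathrm{vol}_{A_0}$$
is bounded, is closed in the sense of distributions, and satisfies
\begin{equation}|\omega|\leq\mathrm{const}\cdot e^{-a\mu d}.\end{equation}

The function $\hat d$ can be much larger than $d$, since we have no control on the diameters of the $A_i$. The next claim shows that this happens only where $\omega$ vanishes. Its constant does not depend on $M'$.

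\head{Claim.} {\it At almost every $p$ with $\omega(p)\neq0$ we have $\hat d(p)\leq\big(1+\frac{\pi}{2T}\big)\,d(p)$.}

\head{Proof of claim.} If $\gamma_p$ contains a vertex $w\neq v$, then $P(p)$ depends only on $w$. There are countably many vertices, and the differential of a locally Lipschitz map vanishes almost everywhere on each level set. So $\omega=0$ at almost every such $p$.

Suppose then that $p\notin A_0$ and that $\gamma_p$ contains no vertex other than $v$. It starts radially, so it lifts to a path in $\hM$ from $A_0$ to $p$. The lift has the same speed as $\gamma_p$, except in the balls of radius $T$ about the vertices $w\neq v$. Such a ball is convex, so $\gamma_p$ meets it in a single segment. This segment is a geodesic of the cone that misses the vertex, so its projection to the link $A_i\times\bS^{r-1}$ has length less than $\pi$ \cite[I.5.10]{BH}. Let $\alpha$ be its projection to $A_i$. By (4) and the triangle inequality, the speed of the lift exceeds that of $\gamma_p$ by at most $(f-\sinh t)|\dot\alpha|\leq|\dot\alpha|$. So each ball adds at most $\pi$ to the length.

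The balls of radius $T$ about distinct vertices, including $v$, are at least $2T$ apart. Hence $\gamma_p$ meets at most $d(p)/(2T)$ of them besides the one about $v$. This proves the claim.

\medskip
The curvatures of $\hM$ are at least $-\kappa^2$ and $A_0$ is compact. By Bishop's inequality, $\{\hat d\leq s\}$ has volume at most $\mathrm{const}\cdot e^{(n-1)\kappa s}$. By (5) and the claim,
$$|\omega|^2\leq\mathrm{const}\cdot\exp\Big(-\frac{2a\mu}{1+\pi/(2T)}\,\hat d\,\Big)$$
almost everywhere. So (3) implies that $\omega$ is square integrable.

Let $\eta$ be the pull-back, to the tube $A_0\times\D^r_{2T}$, of a compactly supported $r$-form on $\D^r_{2T}$ with integral $1$. Then $\eta$ is closed, has compact support, and
$$\int_{\hM}\omega\wedge\eta=\pm\mathrm{vol}(A_0)\neq0.$$
Since $\omega$ is closed, its $L^2$ Hodge decomposition is $\omega=\omega_1+\omega_2$, where $\omega_1$ is harmonic and $\omega_2$ is an $L^2$ limit of differentials of compactly supported smooth forms. By Stokes' theorem $\int\omega_2\wedge\eta=0$. Thus $\omega_1\neq0$, and $*\omega_1$ is the required form. This proves Lemma 1.7.

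\medskip
By Dodziuk's theorem \cite{Do}, the $L^2$-Betti number $b_r^{(2)}(\hM;G)$ is the von Neumann dimension of the space of square integrable harmonic $r$-forms. So it is positive.

We finish with L\"uck's mapping torus argument; see \cite[Chapter 6]{Lu} for it and for the properties of $L^2$-Betti numbers that it uses. Suppose that $\ker\phi$ has a classifying space $K$ with a finite number $\beta$ of cells of dimension at most $r$. For $k\geq1$ let $G_k\subset G$ be the preimage of $k\Z$, a subgroup of index $k$. The manifold $\hM/G_k$ is aspherical, with fundamental group $\phi^{-1}(k\Z)=\ker\phi\rtimes\Z$. So it is homotopy equivalent to the mapping torus of a cellular self-map of $K$, which has at most $\beta$ cells of dimension $r$. Now $L^2$-Betti numbers are homotopy invariant, are multiplied by the index on passing to a subgroup of finite index, and are bounded by the number of cells. Hence
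$$k\,b_r^{(2)}(\hM;G)=b_r^{(2)}(\hM;G_k)\leq\beta$$
for all $k$. This is a contradiction, and Proposition 1.1 is proved.

\sect{Section 2. Aspherical manifolds with hyperbolic fundamental group.}

If we ask only that the fundamental group be word hyperbolic, we can use two dimensional groups with property (T) in place of quaternionic lattices. This reaches all odd dimensions above $3$.

\head{Theorem 2.1.} {\it For every $n\geq5$ there is a closed aspherical $n$-manifold $M$, with word hyperbolic fundamental group, such that $H_2(\ker\phi;\Q)$ is infinite dimensional for every epimorphism $\phi$ from a finite index subgroup of $\pi_1M$ onto $\Z$. In particular $M$ does not virtually fiber.}

\medskip
We use four known results.
\begin{enumerate}
\item[(i)] There is a finite aspherical $2$-complex $K$ whose fundamental group $\Lambda$ is infinite, hyperbolic and has property (T) \cite{Zu, Ol}.
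\item[(ii)] A non-elementary torsion-free hyperbolic group contains malnormal quasiconvex free subgroups of every finite rank, and it is hyperbolic relative to each of them \cite{Ka, Bw}. (Rank two is enough, since a free group of rank two has malnormal subgroups of every finite rank.)
\item[(iii)] If $\Lambda$ is hyperbolic relative to $F$, there is a finite subset of $F-\{1\}$ such that the following holds for every normal subgroup $J$ of $F$ that avoids it. Write $\ncl J$ for the normal closure of $J$ in $\Lambda$. Then $F/J$ embeds in $\Lambda/\ncl J$, which is hyperbolic relative to $F/J$ \cite{Os}. Moreover $\ncl J$ is the free product of the groups $gJg^{-1}$, where $g$ runs over a suitable left transversal of $F\ncl J$ in $\Lambda$ \cite{Su}.
\item[(iv)] A compact aspherical smooth $n$-manifold with boundary, with hyperbolic fundamental group, embeds in a closed aspherical $n$-manifold with hyperbolic fundamental group. This is the hyperbolic reflection group trick of \cite{AOS2}.
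\end{enumerate}

\head{Proof.} Let $B^{n-2}$ and $\Sigma^2$ be closed connected oriented hyperbolic manifolds. Plumb $B\times\D^2$ and $\D^{n-2}\times\Sigma$ once, and attach an orientable $1$-handle. The result $X_0$ is a thickening of $B\vee\Sigma\vee\bS^1$, in which $B$ and $\Sigma$ meet transversely in one point. It is aspherical, and its fundamental group $H=H_0*\langle t\rangle$ is hyperbolic, where $H_0=\pi_1B*\pi_1\Sigma$. We will enlarge $X_0$ so that its fundamental group has property (T).

Let $h_1,\dots,h_k$ be nontrivial generators of $H_0$. Take $K$ and $\Lambda$ from (i), and take $F\subset\Lambda$ from (ii), with basis $u_0,\dots,u_k$. For an integer $l>0$ define an epimorphism $F\to H$ by
$$u_0\mapsto t,\qquad u_i\mapsto t^{2il}\,h_i\,t^{-(2i+1)l}\quad(i\geq1).$$
In the image of a reduced word of length less than $l$, any two consecutive letters $h_i^{\pm1}$, $h_j^{\pm1}$ are separated by a nonzero power of $t$. So the kernel $J$ contains no nontrivial word of length less than $l$, and (iii) applies when $l$ is large. The group $\bar\Lambda=\Lambda/\ncl J$ is hyperbolic relative to the hyperbolic group $H$, hence hyperbolic. It has property (T) because $\Lambda$ does.

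Let $O$ be a wedge of circles with $\pi_1O=F$, and let $W$ be the double mapping cylinder of maps $X_0\leftarrow O\to K$ that induce $H\leftarrow F\to\Lambda$. Then $\pi_1W=\bar\Lambda$. In the universal cover $\widetilde W$, the preimage of $K$ is a classifying space for $\ncl J$. The components of the preimage of $X_0$ are contractible and are indexed by $\Lambda/F\ncl J$. Each is attached along one graph, whose fundamental group maps isomorphically onto the corresponding $gJg^{-1}$. By the free product decomposition in (iii) and the Mayer--Vietoris sequence, $\widetilde W$ is acyclic. So $W$ is aspherical.

Up to homotopy, $W$ is obtained from $X_0$ by attaching finitely many $1$-cells and $2$-cells. Attach to $X_0$ an orientable $1$-handle for each $1$-cell. The new manifold has a spine of codimension two, so every loop in it can be pushed into the boundary. Thus the attaching maps of the $2$-cells are represented by disjoint embedded circles in the boundary, and these have trivial normal bundles. Attaching $2$-handles along them gives a compact manifold $X\supset X_0$ that is homotopy equivalent to $W$. Let $M\supset X$ be given by (iv).

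Let $M'$ be a finite cover of $M$ and let $\phi:\pi_1M'\to\Z$ be onto. Let $X'$ be a component of the preimage of $X$, and let $m$ be the degree of $X'\to X$. By property (T), $\phi$ vanishes on $\pi_1X'$. Hence the infinite cyclic cover of $M'$, which is a classifying space for $\ker\phi$, contains disjoint copies $X_i'$ of $X'$, for $i\in\Z$. Let $B_i,\Sigma_i\subset X_i'$ be the preimages of $B$ and $\Sigma$. These are closed manifolds, $\Sigma_i$ is oriented, and $B_i$ is co-oriented. The intersection number of $\Sigma_i$ with $B_j$ is $\pm m$ if $i=j$, and $0$ otherwise. So the classes $[\Sigma_i]\in H_2(\ker\phi;\Q)$ are linearly independent. This proves Theorem 2.1.

\sect{Appendix. Proof of Lemmas 1.5 and 1.6.}

\noindent{\bf A.1. Proof of Lemma 1.5.}
By (2) we have $g(e^\lambda)=dt^2+g_t$, where
$$g_t=\cosh^2t\;g_{\HH^j}+\sinh^2t\;h_s,\qquad s=\log(\sinh t/\lambda).$$
In the region considered, $s$ stays in the compact interval $[\log\rho_0,\log\rho_1]$, and $t\to\infty$ uniformly as $\lambda\to\infty$. Below, $o(1)$ refers to this limit, and the constants in $O(\delta)$ depend only on $n$.

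Put $U=\frac12h_s^{-1}\partial_sh_s$. Then $|U|\leq\delta/2$, and $\partial_sU=\frac12h_s^{-1}\partial_s^2h_s-2U^2$ has norm at most $\delta$. Since $ds/dt=\coth t$, the shape operator of a level set of $t$ is
$$S=\tfrac12g_t^{-1}\partial_tg_t=(\tanh t)\,I\ \oplus\ (\coth t)(I+U).$$
Hence $S=I+O(\delta)+o(1)$ and $\partial_tS=O(\delta)+o(1)$.

By compactness, the curvature of $h_s$ and the covariant derivative of $U$ are bounded in the metric $h_s$. The metric $g_t$ is a product whose factors are scaled by numbers tending to infinity. So its curvature and the covariant derivative $\nabla S$, measured in $g_t$, are $o(1)$.

The curvature tensor of $g(e^\lambda)$ has three kinds of components. The tangential ones are given by the Gauss equation, in terms of $S$ and the curvature of $g_t$. The mixed ones are given by the Codazzi equation, in terms of $\nabla S$. The radial ones are given by $-\partial_tS-S^2$. So this tensor differs from the tensor of constant curvature $-1$ by $O(\delta)+o(1)$. This proves Lemma 1.5.

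\head{A.2. Proof of Lemma 1.6.}
Use the form $-\sqrt2X_0^2+X_1^2+\dots+X_n^2$ to define the hyperboloid $\HH^n$, and write $\langle\ ,\ \rangle$ for its bilinear form. The isometries of $\HH^n$ whose matrices have entries in $\Z[\sqrt2]$ form a discrete cocompact group (see \cite{Bo, CD}). Let $\Gamma$ be its principal congruence subgroup of level $m\geq3$, which is torsion-free. For $1\leq i\leq n$, a {\it wall of color $i$} is a hyperplane $u^\perp$, where $u$ lies in the $\Gamma$-orbit of the $i$-th basis vector.

Let $u,u'$ be such vectors, of colors $i,j$. Then $\alpha=\langle u,u'\rangle-\delta_{ij}$ lies in $m\Z[\sqrt2]$. The Galois conjugate form is positive definite, and the conjugates of $u,u'$ are unit vectors for it. So $|\bar\alpha|\leq2$. If $\alpha\neq0$, then $|\alpha\bar\alpha|\geq m^2$, which gives $|\langle u,u'\rangle|\geq m^2/2-1$. If $\alpha=0$ and $i=j$, then $u=u'$, by the equality case of the Cauchy--Schwarz inequality. Therefore, for $m$ large:

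\medskip
\noindent{\bf (A.2.1)} {\it Two distinct walls either have different colors and are orthogonal, or are more than $2\sinh^{-1}R$ apart.}

\medskip
In particular the walls form a locally finite family. Let $\widetilde Q$ be the closure of a component of their complement, chosen to contain the point $X_1=\dots=X_n=0$. It is a convex polyhedron. Only finitely many $\Gamma$-translates of $\widetilde Q$ meet a compact fundamental set for $\Gamma$, so the stabilizer $\Gamma_0$ of $\widetilde Q$ acts cocompactly on it. Put $Q=\widetilde Q/\Gamma_0$, and let $x_i$ be the hyperbolic sine of the distance to the union of the walls of color $i$.

Let $p\in\widetilde Q$ and $I$ be as in (a). By (A.2.1), for each $i\in I$ exactly one wall of color $i$ is at distance less than $\sinh^{-1}R$ from $p$, and these walls are mutually orthogonal. Let $u_i$ be their unit normals pointing towards $\widetilde Q$. No other wall passes through $p$. So near $p$ the polyhedron is given by the inequalities $\langle\cdot,u_i\rangle\geq0$, and $x_i=\langle\cdot,u_i\rangle$, for $i\in I$. Completing the $u_i$ to an orthonormal basis of Minkowski space proves (a).

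If $x_i(p)<R$ for all $i$, then by (A.2.1) the box $\{0\leq\langle\cdot,u_i\rangle<R,\ 1\leq i\leq n\}$ meets no wall other than the $u_i^\perp$. So it lies in $\widetilde Q$, and $x$ maps it homeomorphically onto $[0,R)^n$. Distinct boxes are disjoint, and each contains exactly one point of $x^{-1}(0)$. Hence $\Gamma_0$ permutes them freely, with finitely many orbits. There is at least one box, by the choice of $\widetilde Q$. This proves (b), and Lemma 1.6.

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, {\it The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. {\bf 18} (2013).

\bibitem{AOS1} G. Avramidi, B. Okun and K. Schreve, {\it Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. {\bf 226} (2021).

\bibitem{AOS2} G. Avramidi, B. Okun and K. Schreve, {\it Homology growth, hyperbolization, and fibering}, Geom. Funct. Anal. {\bf 34} (2024); arXiv:2301.06112.

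\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, {\it Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BO} R. L. Bishop and B. O'Neill, {\it Manifolds of negative curvature}, Trans. Amer. Math. Soc. {\bf 145} (1969).

\bibitem{Bo} A. Borel, {\it Compact Clifford--Klein forms of symmetric spaces}, Topology {\bf 2} (1963).

\bibitem{Bw} B. H. Bowditch, {\it Relatively hyperbolic groups}, Internat. J. Algebra Comput. {\bf 22} (2012).

\bibitem{BH} M. Bridson and A. Haefliger, {\it Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{CD} R. Charney and M. Davis, {\it Strict hyperbolization}, Topology {\bf 34} (1995).

\bibitem{DJW} M. Davis, T. Januszkiewicz and S. Weinberger, {\it Relative hyperbolization and aspherical bordisms}, J. Differential Geom. {\bf 58} (2001).

\bibitem{Do} J. Dodziuk, {\it De Rham--Hodge theory for $L^2$-cohomology of infinite coverings}, Topology {\bf 16} (1977).

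\bibitem{FJ} F. T. Farrell and L. E. Jones, {\it Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. {\bf 2} (1989).

\bibitem{Gu} L. Guo, {\it Infinitely many commensurability classes of hyperbolic 7-manifolds that fiber over the circle}, arXiv:2611.30871.

\bibitem{IMM} G. Italiano, B. Martelli and M. Migliorini, {\it Hyperbolic 5-manifolds that fiber over $S^1$}, Invent. Math. {\bf 231} (2023).

\bibitem{Ka} I. Kapovich, {\it A non-quasiconvexity embedding theorem for hyperbolic groups}, Math. Proc. Cambridge Philos. Soc. {\bf 127} (1999).

\bibitem{Ki} D. Kielak, {\it Virtual fibring of manifolds and groups}, arXiv:2510.01805.

\bibitem{LR} J.-F. Lafont and L. Ruffoni, {\it Relative cubulation of relative strict hyperbolization} (with an appendix by D. Groves and J. Manning), arXiv:2304.14946.

\bibitem{Lu} W. L\"uck, {\it $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

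\bibitem{NP} T. T. Nguyen Phan, {\it Nonpositively curved manifolds containing a prescribed nonpositively curved hypersurface}, arXiv:1206.0098.

\bibitem{Ol} Y. Ollivier, {\it A January 2005 Invitation to Random Groups}, Ensaios Matem\'aticos {\bf 10} (2005).

\bibitem{O1} P. Ontaneda, {\it Normal smoothings for smooth cube manifolds}, Asian J. Math. {\bf 20} (2016).

\bibitem{O2} P. Ontaneda, {\it Riemannian hyperbolization}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 131} (2020).

\bibitem{Os} D. Osin, {\it Peripheral fillings of relatively hyperbolic groups}, Invent. Math. {\bf 167} (2007).

\bibitem{Pa} P. Pansu, {\it Cohomologie $L^p$ et pincement}, Comment. Math. Helv. {\bf 83} (2008).

\bibitem{Su} B. Sun, {\it Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems}, J. Algebra {\bf 542} (2020).

\bibitem{Zu} A. \.Zuk, {\it Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. {\bf 13} (2003).

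\end{thebibliography}

\end{document}
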